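\documentclass{amsart}
\usepackage{amssymb,latexsym}
\newcommand{\NN}{{\bf N}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\mm}{{\mathfrak m}}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{On the Pfaffian number of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the perfect matching polynomial of any graph on $2n$ vertices is
a linear combination of $2^{O(n(\log\log n)^{2})}$ Pfaffians of signed
adjacency matrices. In particular, that many signed determinants suffice to
express the $n\times n$ permanent. The known lower bound is $2^{\Omega(n)}$,
so the exponent is optimal up to the factor $(\log\log n)^{2}$. The same upper
bound holds for the tensor rank of the determinant, uniformly over all fields.
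\end{abstract}

\maketitle

Let $G$ be a graph on the vertices $1,\ldots,2n$, with a variable $z_{e}$ for
each edge. A signing $\epsilon\colon E(G)\to\{\pm1\}$ defines a skew-symmetric
matrix $A_{\epsilon}$, whose entry in position $(i,j)$, $i<j$, is
$\epsilon(e)z_{e}$ if $e=ij$ is an edge and $0$ otherwise. Its Pfaffian is
$$\Pf A_{\epsilon}=\sum_{M}\sgn(M)\prod_{e\in M}\epsilon(e)z_{e},$$
where $M$ runs through the perfect matchings of $G$. The Pfaffian number of
$G$ is
$$\pf(G)=\min\Big\{k\;\Big|\;\sum_{M}\prod_{e\in M}z_{e}
=\sum_{j=1}^{k}c_{j}\Pf A_{\epsilon_{j}},\ c_{j}\in\QQ\Big\}.$$
For $G=K_{n,n}$ this is the quantitative form of P\'olya's problem: how many
determinants, each obtained by changing signs of entries, does it take to
express the permanent?

Planar graphs need only one Pfaffian \cite{K}, and graphs of genus $g$ need at
most $4^{g}$, see \cite{GL} and \cite{T}. Small values of $\pf(G)$ are studied
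in \cite{N}. Junchaya, Miranda and Lucchesi \cite{JML} proved that $\pf(G)$ is
unbounded, and Pant and Singh \cite{PS} proved that
\begin{equation}\label{lower}
\pf(K_{2n})\geq\pf(K_{n,n})\geq(8/3)^{\lfloor n/3\rfloor}.
\end{equation}
For these graphs the genus bound is $2^{\Theta(n^{2})}$. This is worse than
the trivial bound, the number of perfect matchings, which is $n^{n-o(n)}$.
We shall prove that
$$\pf(G)\leq 2^{O(n(\log\log n)^{2})}$$
for every $G$. We do not decide whether the factor $(\log\log n)^{2}$ can be
removed.

The bound comes from a formula for the determinant of a generic $n\times n$
matrix $(z_{ij})$. Over a field $K$, let $\rho(n)$ be the least number of
products
$$\prod_{i=1}^{n}\Big(\sum_{j\in T_{i}}z_{ij}\Big),\qquad
T_{1},\ldots,T_{n}\subset\{1,\ldots,n\},$$
whose linear span contains $\det(z_{ij})$, and put
$$\gamma(t)=\max\{\rho(j)^{1/j}\mid 1\leq j\leq t\}.$$
The tensor rank of the determinant is at most $\rho(n)$. Houston, Goucher and
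Johnston \cite{HGJ} wrote the determinant as a combination of such products,
with one term for each family $P$ of disjoint subsets of $\{1,\ldots,n\}$ of
size at least two, the coefficient being $\pm|P|!$. Hence $\rho(n)$ is at most
the Bell number $B_{n}=n^{n-o(n)}$, and
\begin{equation}\label{charp}
\rho(n)\leq p^{n}\qquad\text{in characteristic }p>0,
\end{equation}
because only the families with $|P|<p$ survive. In characteristic zero the
bound on the tensor rank was lowered to $B_{n}-2^{n-1}+n+1$ in \cite{JCK}.

We regard the determinant as a Vandermonde determinant $\Delta$ in several
variables, decompose $\Delta^{2}$, and then divide by $\Delta$. In one variable
$\Delta^{2}$ corresponds to the Hankel determinant, whose Waring rank is only
exponential, as noted by Pratt \cite{P}. In several variables we pass to jets
of high order along a grid. That this enlarges the dimension very little is
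the idea behind the multiplicity codes of Kopparty, Saraf and Yekhanin
\cite{KSY}. The division rests on MacMahon's master theorem \cite{M}.

Logarithms are to base $2$, and all implied constants are absolute. For
$m\geq1$ put $q=m^{2}$, $d=2m^{4}$ and
$$\Lambda_{m}=\Big\{\lambda\in\NN^{m}\;\Big|\;
\sum_{l=1}^{m}\lfloor\lambda_{l}/q\rfloor\leq q\Big\},\qquad
N_{m}=|\Lambda_{m}|=q^{m}\binom{q+m}{m}.$$
This is a lower set: with $\lambda$ it contains every $\mu\in\NN^{m}$ such that
$\mu\leq\lambda$ coordinatewise. Its elements satisfy
$|\lambda|\leq q^{2}+mq\leq d$. Let $t_{m}$ be the number of monomials in $m+1$
variables whose degree is at least $q$ and at most $q+m$. Then
\begin{equation}\label{tm}
t_{m}\leq(m+1)\binom{q+2m}{m}
\leq(m+1)\Big(1+\frac mq\Big)^{m}\binom{q+m}{m}
\leq e(m+1)\binom{q+m}{m}.
\end{equation}

To end up with coefficients $0$ and $1$ we must control the numbers that occur.
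Let $\|f\|$ denote the sum of the absolute values of the coefficients of
$f\in\ZZ[1/d!][x_{0},\ldots,x_{m}]$. The \emph{size} of $f$ is the least
integer $b\geq1$ such that
$$\deg f\leq b,\qquad \|f\|\leq2^{b},\qquad
(d!)^{b}f\in\ZZ[x_{0},\ldots,x_{m}].$$
We call polynomials of size $m^{O(1)}$ \emph{small}. A product of $m^{O(1)}$
small polynomials is small, and so is a sum of $2^{m^{O(1)}}$ of them. Note that
$N_{m}$ and $t_{m}$ are $2^{m^{O(1)}}$. Smallness is also preserved if we delete
monomials, or translate the variables by integers of absolute value at most
$d$. Only a bounded number of these operations will be composed below.

\begin{proposition}\label{blocks}
There are disjoint sets $Z_{a}$ of $t_{m}$ elements each, indexed by
$a\in\{0,\ldots,q-1\}^{m}$, integers $P_{\beta,\lambda}$, and small polynomials
$w_{\beta,\beta'}$ in $x_{1},\ldots,x_{m}$, such that
$$x^{\lambda+\mu}=\sum_{a}\ \sum_{\beta,\beta'\in Z_{a}}
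P_{\beta,\lambda}\,P_{\beta',\mu}\,w_{\beta,\beta'}
\qquad\text{for all }\lambda,\mu\in\Lambda_{m}.$$
\end{proposition}

\begin{proof}
Put $g_{0}=x_{0}$ and $g_{l}=x_{l}(x_{l}-1)\cdots(x_{l}-q+1)$ for
$1\leq l\leq m$. Every $f\in\QQ[x_{0},\ldots,x_{m}]$ has a unique expansion
$$f=\sum_{\alpha\in\NN^{m+1}}g^{\alpha}f_{\alpha},$$
where $f_{\alpha}\in\QQ[x_{1},\ldots,x_{m}]$ has degree less than $q$ in each
variable. Since the $g_{l}$ are monic, the $f_{\alpha}$ have integer
coefficients if $f$ does. Let $s=2q+m+1$, and define a linear map $\pi$ by
$$\pi(f)=\sum_{|\alpha|<s}g^{\alpha}f_{\alpha}\Big|_{x_{0}=1}.$$
It vanishes on $I^{s}$, where $I=(g_{0},\ldots,g_{m})$.

The map $\pi$ preserves smallness. Indeed, the expansion is computed by
repeatedly replacing $x_{l}^{q}$ by the symbol $g_{l}$ plus terms of lower
degree in $x_{l}$. This takes at most $\deg f$ rounds, and each round multiplies
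the norm by at most $\|g_{l}\|=q!$. Substituting the polynomials $g_{l}$ for the
symbols multiplies it by at most $(q!)^{\deg f}$. Degrees and denominators do
not grow.

The complete intersection $I$ is the product of the maximal ideals $\mm_{a}$ of
the points $(0,a)$, so $I^{s}=\bigcap_{a}\mm_{a}^{s}$. Put
$$h_{a}=\prod_{l=1}^{m}\ \prod_{\substack{0\leq c<q\\ c\neq a_{l}}}
\frac{x_{l}-c}{a_{l}-c},\qquad E_{a}=1-(1-h_{a}^{s})^{s}.$$
Then $E_{a}$ is small, $E_{a}\equiv1$ modulo $\mm_{a}^{s}$, and
$E_{a}\in\mm_{a'}^{s}$ for $a'\neq a$.

Let $\lambda\in\Lambda_{m}$. The expansion of $x^{\lambda}$ only involves
exponents $\alpha$ with $\alpha_{0}=0$ and
$\alpha_{l}\leq\lfloor\lambda_{l}/q\rfloor$, hence with $|\alpha|\leq q$.
So we may form
$$F_{\lambda}=\sum_{\alpha}x_{0}^{q-|\alpha|}\,g^{\alpha}\,
(x^{\lambda})_{\alpha}\ \in I^{q}.$$
A product $(x^{\lambda})_{\alpha}(x^{\mu})_{\alpha'}$ has degree less than $2q$
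in each variable, so its expansion is at most linear in each of
$g_{1},\ldots,g_{m}$. The expansion of $F_{\lambda}F_{\mu}$ therefore stops in
degree $2q+m<s$, and
$$\pi(F_{\lambda}F_{\mu})=F_{\lambda}F_{\mu}\big|_{x_{0}=1}=x^{\lambda+\mu}.$$

Let $\{v_{\beta}\}_{\beta\in Z_{a}}$ be the monomials in
$x_{0},x_{1}-a_{1},\ldots,x_{m}-a_{m}$ of degrees $q,\ldots,q+m$. As
$F_{\lambda}\in\mm_{a}^{q}$, Taylor expansion gives integers
$P_{\beta,\lambda}$ with
$$F_{\lambda}\equiv\sum_{\beta\in Z_{a}}P_{\beta,\lambda}v_{\beta}
\pmod{\mm_{a}^{q+m+1}}.$$
Both sides lie in $\mm_{a}^{q}$, so the product of two such congruences holds
modulo $\mm_{a}^{s}$. Thus
$$F_{\lambda}F_{\mu}\equiv\sum_{a}\ \sum_{\beta,\beta'\in Z_{a}}
P_{\beta,\lambda}P_{\beta',\mu}\,E_{a}v_{\beta}v_{\beta'}\pmod{I^{s}}.$$
Now apply $\pi$, and take $w_{\beta,\beta'}=\pi(E_{a}v_{\beta}v_{\beta'})$.
\end{proof}

In the next two propositions $K$ has characteristic zero or larger than $d$.
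Identities with coefficients in $\ZZ[1/d!]$ then remain valid over $K$, and we
also use the word small for the image of a small polynomial. Let
$\Lambda=\{\lambda_{1},\ldots,\lambda_{n}\}\subset\Lambda_{m}$ be a lower set,
let $X_{1},\ldots,X_{n}$ be disjoint $m$-tuples of variables, and let
$$\Delta=\det\big(X_{i}^{\lambda_{j}}\big)_{1\leq i,j\leq n}.$$

\begin{proposition}\label{square}
The polynomial $\Delta^{2}$ is a linear combination of at most
$$\binom{q^{m}t_{m}}{n}^{2}\big(2\gamma(t_{m})\big)^{n}$$
products $w(X_{1})\cdots w(X_{n})$ with $w$ small.
\end{proposition}

\begin{proof}
Take new variables $u_{1},\ldots,u_{n}$ and write
$\langle f\rangle=\sum_{i}u_{i}f(X_{i})$. The multivariate Hankel matrix
$H=(\langle x^{\lambda+\mu}\rangle)_{\lambda,\mu\in\Lambda}$ has determinant
$u_{1}\cdots u_{n}\Delta^{2}$. By Proposition \ref{blocks} we have $H=P^{T}YP$.
Here $P=(P_{\beta,\lambda})$ has $q^{m}t_{m}$ rows and $n$ columns, and $Y$ is
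block diagonal with blocks
$(\langle w_{\beta,\beta'}\rangle)_{\beta,\beta'\in Z_{a}}$. By Cauchy--Binet,
$$\det H=\sum_{S,S'}\det P_{S}\,\det P_{S'}\,\det Y_{S,S'},$$
where $S$ and $S'$ run through the sets of $n$ rows of $P$.

A nonzero minor $\det Y_{S,S'}$ is, up to sign, a product of minors of the
blocks. Their orders are at most $t_{m}$ and add up to $n$. Apply the definition
of $\rho$ to each of them. This writes $\det Y_{S,S'}$ as a linear combination
of at most $\gamma(t_{m})^{n}$ products
$\langle w_{1}\rangle\cdots\langle w_{n}\rangle$, where each $w_{j}$ is a sum of
at most $t_{m}$ of the $w_{\beta,\beta'}$. By Ryser's formula \cite{R}, the
coefficient of $u_{1}\cdots u_{n}$ in such a product is
$$\per\big(w_{j}(X_{i})\big)=\sum_{T\subset\{1,\ldots,n\}}(-1)^{n-|T|}
\prod_{i=1}^{n}\Big(\sum_{j\in T}w_{j}\Big)(X_{i}).$$
Each polynomial $\sum_{j\in T}w_{j}$ is a sum of at most $N_{m}t_{m}$ of the
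$w_{\beta,\beta'}$, so it is small.
\end{proof}

\begin{proposition}\label{divide}
If $\Delta^{2}$ is a linear combination of $r$ products
$w(X_{1})\cdots w(X_{n})$ with $w$ small, and $m\geq2$, then
$\rho(n)\leq m^{O(n)}r$.
\end{proposition}

\begin{proof}
Let $U$ be the span of the monomials $x^{\lambda}$, $\lambda\in\Lambda$. In
multi-index notation, put
$$L_{j}=\sum_{\mu\in\Lambda}(-1)^{|\mu|-|\lambda_{j}|}
\binom{\mu}{\lambda_{j}}\binom{x}{\mu}.$$
These polynomials are small. Since $\Lambda$ is a lower set, they lie in $U$,
and binomial inversion gives $L_{j}(\lambda_{i})=\delta_{ij}$. The change of
basis from the $x^{\mu}$ to the $\binom{x}{\mu}$ is triangular with diagonal
entries $1/\mu!$, and the one from the $\binom{x}{\mu}$ to the $L_{j}$ is
unitriangular. Hence
$$D=\det\big(L_{j}(X_{i})\big)$$
is a nonzero constant multiple of $\Delta$.

Let ${\mathfrak n}_{i}\subset K[X_{i}]$ be the ideal of the point $\lambda_{i}$,
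and work in the local algebra
$$R=\bigotimes_{i=1}^{n}K[X_{i}]/{\mathfrak n}_{i}^{d+1}.$$
The $i$-th row of the matrix $B=\big(\delta_{ij}-L_{j}(X_{i})\big)$ has its
entries in ${\mathfrak n}_{i}$. MacMahon's master theorem \cite{M} says that,
over any commutative ring,
$$\det\big(1-{\rm diag}(\xi)B\big)^{-1}=\sum_{k\in\NN^{n}}\xi^{k}\,
[y^{k}]\prod_{i=1}^{n}(By)_{i}^{k_{i}},$$
where $[y^{k}]$ extracts the coefficient of $y^{k}$. In $R$ the terms with some
$k_{i}>d$ vanish, so we may set $\xi_{1}=\cdots=\xi_{n}=1$. With
$$\Phi_{i}(y,x)=\sum_{k=0}^{d}y_{i}^{d-k}
\Big(y_{i}-\sum_{j=1}^{n}y_{j}L_{j}(x)\Big)^{k}$$
this gives
$$D^{-1}=[y_{1}^{d}\cdots y_{n}^{d}]\ \prod_{i=1}^{n}\Phi_{i}(y,X_{i})
\qquad\text{in }R.$$
The product is a form of degree $nd$ in $y$. For any such form $\Phi$ we have
\begin{equation}\label{grid}
[y_{1}^{d}\cdots y_{n}^{d}]\,\Phi=\frac{1}{(d!)^{n}}
\sum_{y\in\{0,\ldots,d\}^{n}}\Phi(y)\prod_{i=1}^{n}(-1)^{d-y_{i}}\binom{d}{y_{i}}.
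\end{equation}
Indeed, every other monomial of degree $nd$ has an exponent less than $d$, and
is killed by the $d$-th finite difference in that variable. (Formula
\eqref{grid} amounts to a power sum decomposition of the monomial
$(y_{1}\cdots y_{n})^{d}$. Over the complex numbers its rank is $(d+1)^{n-1}$
by \cite{RS}, so the grid is nearly as small as possible.)

Now $\Delta$ is a constant multiple of $\Delta^{2}D^{-1}$. So in $R$ it is a
linear combination of at most $(d+1)^{n}r$ products
$$\prod_{i=1}^{n}w(X_{i})\,\Phi_{i}(y,X_{i}),\qquad y\in\{0,\ldots,d\}^{n},$$
and each of the $n$ factors is small. Let
$\tau_{i}\colon K[X_{i}]/{\mathfrak n}_{i}^{d+1}\to U$ be the linear map that
takes the Taylor polynomial of degree $d$ at $\lambda_{i}$, expands it in
monomials, and deletes those with exponent outside $\Lambda$. It preserves
smallness. It is the identity on $U$, because $|\lambda|\leq d$ on $\Lambda$.
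Therefore $\tau_{1}\otimes\cdots\otimes\tau_{n}$ fixes $\Delta\in U^{\otimes n}$,
and we obtain an identity of polynomials
$$\Delta=\sum c\,f_{1}(X_{1})\cdots f_{n}(X_{n})$$
with at most $(d+1)^{n}r$ terms, in which $c\in K$ and every $f_{i}\in U$ is
small.

After multiplication by a power of $d!$, each $f_{i}$ has integer coefficients
of absolute value at most $2^{m^{O(1)}}$. Separate the positive coefficients
from the negative ones and write them in binary. This expresses $f_{i}$ as a
linear combination of $m^{O(1)}$ polynomials $\sum_{j\in T}x^{\lambda_{j}}$.
Multiplying out leaves $m^{O(n)}r$ terms. Finally, the monomials
$\prod_{i}X_{i}^{\lambda_{j_{i}}}$ are linearly independent, so the identity
persists when $X_{i}^{\lambda_{j}}$ is replaced by $z_{ij}$.
\end{proof}

\begin{corollary}\label{rho}
Over every field, $\rho(n)\leq2^{O(n(\log\log n)^{2})}$.
\end{corollary}

\begin{proof}
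Let $n$ be large and choose $m$ with $N_{m-1}<n\leq N_{m}$. Then $m\leq\log n$.
From
$$\frac{m^{2m}}{m!}\leq\binom{m^{2}+m}{m}\leq e\,\frac{m^{2m}}{m!}$$
we get $m^{4m}/m!\leq N_{m}\leq e^{5}m^{3}N_{m-1}\leq e^{5}m^{3}n$. Together
with \eqref{tm} this gives
$$q^{m}t_{m}\leq e^{6}(m+1)m^{3}n\qquad\text{and}\qquad
t_{m}^{2}\leq\frac{e^{9}(m+1)^{2}m^{3}}{m!}\,n\leq n.$$
In particular $\binom{q^{m}t_{m}}{n}\leq(eq^{m}t_{m}/n)^{n}=m^{O(n)}$.

Deleting maximal elements from $\Lambda_{m}$, one at a time, we find a lower set
$\Lambda$ with exactly $n$ elements. If the characteristic is zero or larger
than $d$, then Propositions \ref{square} and \ref{divide} yield
$$\rho(n)^{1/n}\leq(\log n)^{C}\gamma(\sqrt n)$$
for an absolute constant $C$. In the remaining characteristics the same
inequality follows from \eqref{charp}, as $d\leq2(\log n)^{4}$. So it holds over
every field, for all $n$ above an absolute constant $n_{0}$. It follows that
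$$\gamma(t)\leq(\log t)^{C}\gamma(\sqrt t)\qquad\text{for }t\geq n_{0}^{2}.$$
After at most $\log\log n$ square roots the argument drops below $n_{0}^{2}$,
and there we use $\gamma(t)\leq t$, which holds since $\rho(j)\leq j!$. Hence
$\gamma(n)\leq n_{0}^{2}(\log n)^{C\log\log n}$.
\end{proof}

\begin{corollary}\label{main}
Every graph $G$ on $2n$ vertices satisfies
$$\pf(G)\leq2^{O(n(\log\log n)^{2})}.$$
In particular, by \eqref{lower}, both $\log\pf(K_{n,n})$ and $\log\pf(K_{2n})$
lie between $\Omega(n)$ and $O(n(\log\log n)^{2})$.
\end{corollary}

\begin{proof}
Take $K=\QQ$. We show that $\pf(G)\leq16^{n}\rho(n)$. Since $\sgn(M)^{2}=1$, it
suffices to write the function $\sgn$ on perfect matchings as a linear
combination of that many functions $M\mapsto\prod_{e\in M}\epsilon(e)$.

Let $S(M)$ be the set of the smaller endpoints of the edges of $M$. Fix a set
$S$ of $n$ vertices, and number both $S$ and its complement in increasing order.
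A matching with $S(M)=S$ then defines a permutation $\sigma$ of
$\{1,\ldots,n\}$, and $\sgn(M)=\pm\sgn(\sigma)$ with a sign that depends only on
$S$. Comparing coefficients in a shortest formula for the determinant gives
$$\sgn(\sigma)=\sum c\,\prod_{i=1}^{n}{\bf 1}[\sigma(i)\in T_{i}],$$
a sum of $\rho(n)$ terms. For each term define $h\colon E(G)\to\{0,1\}$ as
follows. Put $h(e)=1$ if, for some $i$ and some $j\in T_{i}$, the smaller
endpoint of $e$ is the $i$-th vertex of $S$ and the larger one is the $j$-th
vertex of the complement. Otherwise put $h(e)=0$. Then $\prod_{e\in M}h(e)$
equals $\prod_{i}{\bf 1}[\sigma(i)\in T_{i}]$ if $S(M)=S$, and vanishes if
$S(M)\neq S$. Summing over $S$, we have written $\sgn(M)$ as a linear
combination of at most $4^{n}\rho(n)$ functions $\prod_{e\in M}h(e)$.

It remains to replace each $h$ by signings. Let $\eta=2h-1$, and let $e_{v}$ be
the edge of $M$ at the vertex $v$. Since $h^{2}=h$,
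$$\prod_{e\in M}h(e)=\prod_{v=1}^{2n}\frac{1+\eta(e_{v})}{2}
=4^{-n}\sum_{W\subset\{1,\ldots,2n\}}\ \prod_{e\in M}\eta(e)^{|e\cap W|}.$$
Each $e\mapsto\eta(e)^{|e\cap W|}$ is a signing. So $\pf(G)\leq16^{n}\rho(n)$,
and Corollary \ref{rho} applies.
\end{proof}

\begin{corollary}
For a generic $n\times n$ matrix $Z$ there are $k=2^{O(n(\log\log n)^{2})}$
matrices $S_{j}\in\{\pm1\}^{n\times n}$ and rational numbers $c_{j}$ with
$$\per Z=\sum_{j=1}^{k}c_{j}\det(S_{j}\circ Z),$$
where $\circ$ is the entrywise product. Moreover, the tensor rank of the
$n\times n$ determinant is at most $2^{O(n(\log\log n)^{2})}$ over every field,
with a constant that does not depend on the field.
\end{corollary}

\begin{proof}
For $K_{n,n}$ with parts $\{1,\ldots,n\}$ and $\{n+1,\ldots,2n\}$, the perfect
matching polynomial is $\per Z$, and $\Pf A_{\epsilon}$ is $(-1)^{n(n-1)/2}$
times the determinant of the upper right block of $A_{\epsilon}$. So the first
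claim is a case of Corollary \ref{main}. The second follows from Corollary
\ref{rho}, since each product counted by $\rho(n)$ has tensor rank at most one.
\end{proof}

\begin{thebibliography}{KSY}

\bibitem[GL]{GL} A. Galluccio and M. Loebl, \emph{On the theory of Pfaffian
orientations I. Perfect matchings and permanents}, Electron. J. Combin.
\textbf{6} (1999), R6.

\bibitem[HGJ]{HGJ} R. Houston, A. P. Goucher and N. Johnston, \emph{A new
formula for the determinant and bounds on its tensor and Waring ranks},
arXiv:2301.06586.

\bibitem[JCK]{JCK} J.-H. Ju, H. Choi and T. Kim, \emph{Improved upper bounds
for the rank of the determinant tensor via Glynn's formula}, arXiv:2610.18394.

\bibitem[JML]{JML} E. Junchaya, A. A. A. Miranda and C. L. Lucchesi,
\emph{Lower bounds for the Pfaffian number of graphs}, WG 2026, LIPIcs
\textbf{376}, 28:1--28:15, arXiv:2603.00334.

\bibitem[K]{K} P. W. Kasteleyn, \emph{Graph theory and crystal physics}, in:
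Graph Theory and Theoretical Physics, Academic Press, 1967, 43--110.

\bibitem[KSY]{KSY} S. Kopparty, S. Saraf and S. Yekhanin, \emph{High-rate codes
with sublinear-time decoding}, J. ACM \textbf{61} (2014), Article 28.

\bibitem[M]{M} P. A. MacMahon, \emph{Combinatory Analysis}, Vol. I, Cambridge
University Press, 1915.

\bibitem[N]{N} S. Norine, \emph{Drawing 4-Pfaffian graphs on the torus},
Combinatorica \textbf{29} (2009), 109--119.

\bibitem[PS]{PS} P. Pant and R. Singh, \emph{Exponential lower bounds for the
Pfaffian number of graphs}, arXiv:2605.21077.

\bibitem[P]{P} K. Pratt, \emph{Waring rank, parameterized and exact
algorithms}, arXiv:1807.06194.

\bibitem[RS]{RS} K. Ranestad and F.-O. Schreyer, \emph{On the rank of a
symmetric form}, J. Algebra \textbf{346} (2011), 340--342.

\bibitem[R]{R} H. J. Ryser, \emph{Combinatorial Mathematics}, Carus
Mathematical Monographs 14, Mathematical Association of America, 1963.

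\bibitem[T]{T} G. Tesler, \emph{Matchings in graphs on non-orientable
surfaces}, J. Combin. Theory Ser. B \textbf{78} (2000), 198--231.

\end{thebibliography}

\end{document}
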